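# Adiabatic twist flow and polynomial-size quantum circuits for nested (super)spin chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a quantum circuit of size poly$(N,1/\varepsilon)$ which diagonalizes, with error $\varepsilon$ in operator norm, all transfer matrices of the periodic homogeneous $gl(K|M)$ spin chain of length $N$. The eigenstates are labelled by standard Young tableaux, and the same construction serves for all ranks. In particular, every Bethe eigenstate of the $SU(K)$ chain and of the supersymmetric $t$–$J$ model can be prepared in polynomial time. The circuit repeatedly turns the twist of one particle by $2\pi$. Its analysis rests on an adiabatic estimate for the trigonometric Knizhnik–Zamolodchikov equation which needs no lower bound on the level spacing.

## 1 Introduction

The Bethe ansatz reduces the diagonalization of an integrable chain to algebraic equations, but it does not make the eigenvectors easy to handle. A state with $n$ magnons is a sum of $n!$ plane waves, and in higher rank each amplitude is again a Bethe wave function. For free fermions all eigenstates are produced by quantum circuits of polynomial size. It has been asked repeatedly whether this remains true for interacting chains.

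The circuits built from the Bethe wave function [1–3] need exponential quantum or classical resources when the number of magnons is proportional to the length. Nested chains were first treated in [4], with a gate count proportional to the dimension of the weight space. An adiabatic approach was proposed in [5]. There the polynomial cost is supported by the thermodynamic Bethe ansatz for XXZ ground states and by numerics for Richardson–Gaudin models, while general eigenstates of the chain are left open. The difficulty is that one needs a gap, and the higher charges which should provide it are exponentially complicated.

In the present paper we solve this problem for the isotropic periodic chains of arbitrary rank, bosonic or supersymmetric. We treat all eigenstates, use no string hypothesis and never solve the Bethe equations. Instead of looking for a gap, we choose a time evolution which is itself integrable, in the sense of [6]. Its monodromy is known exactly, and we show that this bounds the nonadiabatic transitions by a polynomial in $N$ divided by the running time.

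Relations between Bethe vectors, monodromy and crystal or canonical bases have a long history [7]. The Kazhdan–Lusztig basis which we need, and its connection with cyclage of tableaux, were studied in [8,9]. What we add is the quantitative estimate of sec. 3 and the circuit of sec. 4. The longer proofs are given in the appendices.

## 2 Transfer matrices and dynamical Hamiltonians

The transfer matrices of the homogeneous $gl(K)$ chain with twist $g$ act on $(\mathbb C^K)^{\otimes N}$, $N\ge2$, by

$$\mathbf t^\lambda(u)=\mathrm{tr}_\lambda\big[(u+i\mathcal P_N)\cdots(u+i\mathcal P_1)\,\pi_\lambda(g)\big],\qquad \mathcal P_j=\sum_{a,b}e^{(j)}_{ba}\otimes\pi_\lambda(e_{ab}).\tag{1}$$

At $g=1$ they are linear combinations of site permutations. For $K\ge N$ they generate the homogeneous Bethe subalgebra $\mathcal B\subset\mathbb C[S_N]$. It does not depend on $K$, and it contains the Hamiltonian $\sum_{j\bmod N}(j,j+1)$. By a theorem of Mukhin, Tarasov and Varchenko [10], $\mathcal B$ is diagonalizable with simple spectrum on every irreducible representation $S^\lambda$ of $S_N$. We call its eigenlines the *Bethe lines*.

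Put $\mathcal K=\bigoplus_{\lambda\vdash N}S^\lambda$. We use Young's orthonormal basis $|P\rangle$, indexed by standard tableaux, as the computational basis of $\mathcal K$. Our main result is the following.

**Theorem 1.** *The Bethe lines in $S^\lambda$ have a labelling $\psi_P$ by the standard tableaux of shape $\lambda$ with the following property. For every $0<\varepsilon<1$ there are a unitary $Z$ on $\mathcal K$, with $Z|P\rangle\in\psi_P$ for all $P$, and a quantum circuit which implements $Z$ with error at most $\varepsilon$ in operator norm. The circuit is produced by a classical algorithm in time* poly$(N,1/\varepsilon)$.

Ancillas are allowed and are returned to their initial state, within the same error. Throughout, $m=N(N-1)/2$, and $C$ denotes absolute constants which may change from line to line.

To construct the circuit we take $K=N$ and restrict to the subspace $\mathcal H$ in which each colour occurs once. Its basis vectors are $|n_1,\dots,n_N\rangle$, where $n_a$ is the position of colour $a$. Site permutations and colour permutations commute, and

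$$\mathcal H=\bigoplus_{\lambda\vdash N}S^\lambda_{\rm site}\otimes S^\lambda_{\rm colour}.$$

Let $s_{ab}$ exchange the colours $a$ and $b$, and let $\sigma_{ab}=\mathrm{sgn}(n_a-n_b)$. For $g=\mathrm{diag}(x_a)$, $x_a=e^{i\phi_a}$, define the Hermitian operators

$$G_a=\sum_{b\ne a}r_{ab}(\phi_a-\phi_b),\qquad r_{ab}(\theta)=\tfrac12\,s_{ab}\big(\cot\tfrac\theta2+i\sigma_{ab}\big).\tag{2}$$

These are the dynamical Hamiltonians of the chain. Cyclicity of the trace gives

$$\mathrm{tr}\,\pi_\lambda(e_{ab}e_{ba}g)=\frac{x_a}{x_a-x_b}\,(x_a\partial_{x_a}-x_b\partial_{x_b})\chi_\lambda(g).$$

It follows that the coefficient of $u^{N-2}$ in (1), restricted to $\mathcal H$, is $\sum_a(\partial_a\chi_\lambda)G_a$ plus a scalar, where $\partial_a=\partial/\partial\phi_a$. The character can be replaced by any class function without spoiling the commutativity of the transfer matrices [11,12]. When the $x_a$ are distinct, the gradient of a class function is arbitrary. Hence the $G_a$ commute with each other and with all $\mathbf t^\lambda(u)$.

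## 3 The adiabatic estimate

In this section we formulate the estimate on which the construction depends. It is proved in appendix C.

Since $[G_a,G_b]=0$ and $\partial_aG_b=\partial_bG_a$, the trigonometric Knizhnik–Zamolodchikov (KZ) system

$$\partial_a\Psi=k\,G_a\Psi,\qquad a=1,\dots,N,\tag{3}$$

is compatible for every $k\in\mathbb C$. Its solutions depend only on the differences of the $\phi_a$, because $\sum_aG_a=0$. We consider it on the alcove

$$\mathcal A=\{\phi_1<\dots<\phi_N<\phi_1+2\pi\},$$

and denote the solution space by $\mathrm{Sol}_k$ and the transport from $\phi$ to $\phi'$ by $U_k(\phi',\phi)$. For $k=it$ the transport is unitary, and $t\to\infty$ is the adiabatic limit.

The $G_a$ have simple joint spectrum at every point of $\mathcal A$ (appendix A.1). Let $\Pi_j(\phi)$, $j=1,\dots,N!$, be their eigenprojectors, continuous in $\phi$.

**Theorem 2.** *For all $t>0$ and all $\phi,\phi'\in\mathcal A$ there is a unitary $W$ such that $W\Pi_j(\phi)W^{-1}=\Pi_j(\phi')$ for every $j$, and*

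$$\|U_{it}(\phi',\phi)-W\|\le CN^9/t.\tag{4}$$

No level spacing enters (4), and the two points may be arbitrarily close to the boundary of the alcove. The proof uses a basis of solutions which is holomorphic for $\mathrm{Re}\,k>0$ and whose Gram matrix $\Gamma$ at $k=it$ does not depend on $\phi$. The error is controlled by $\int\|\log\Gamma\|\,dt$. Because of the logarithm, crude exponential bounds on $\Gamma$ give a polynomial bound on the error.

Let us illustrate this for $N=2$. The levels are $\pm1/(2\sin\frac\theta2)$, where $\theta=\phi_2-\phi_1$. The basis consists of the solution which is symmetric at $\theta=0$ and the one which is symmetric at $\theta=2\pi$. Formula (9) below gives

$$\Gamma=\begin{pmatrix}1&1/\cosh\pi t\\ 1/\cosh\pi t&1\end{pmatrix}.$$

The off-diagonal entry is the known transition amplitude of the Allen–Eberly two-level model [13].

## 4 Twist flow and cyclage

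We now derive Theorem 1 from (4). The elementary step is a full turn of the twist of the last colour. It permutes the Bethe lines, and repeating it brings any of them to the ferromagnetic vacuum.

### 4.1 One turn of the twist

Let $G(\theta)=\sum_{b<N}r_{Nb}(\theta)$, and let $V(\delta)$ be the evolution operator of $\partial_\theta\Psi=itG(\theta)\Psi$ from $\theta=\delta$ to $\theta=2\pi-\delta$. It commutes with the permutations of the first $N-1$ colours. By the branching rule,

$$\mathcal H=\bigoplus_{\mu\vdash N-1}\mathcal K_\mu\otimes S^\mu,\qquad \mathcal K_\mu=\bigoplus_{\lambda=\mu+\square}S^\lambda\subset\mathcal K,\qquad V(\delta)=\bigoplus_\mu V_\mu\otimes1.$$

**Proposition 3.** *For each $\mu$ there is a permutation $\tau_\mu$ of the Bethe lines in $\mathcal K_\mu$, independent of $t$ and $\delta$, such that for $0<\delta<1$ the operator $V_\mu$ is within*

$$C\,(N^9/t+Nt\delta)\tag{5}$$

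*of a unitary taking every Bethe line $\psi$ to $\tau_\mu\psi$.*

To prove this, we approach the edge of the alcove along

$$\gamma_\epsilon(\theta)=(\epsilon^{N-1},\dots,\epsilon^2,\epsilon,\theta).$$

As $\epsilon\to0$, the transport from $\gamma_\epsilon(\delta)$ to $\gamma_\epsilon(2\pi-\delta)$ tends to $V(\delta)$. Let $\Pi_j^+$ and $\Pi_j^-$ be the limits of $\Pi_j(\gamma_\epsilon(\delta'))$ and $\Pi_j(\gamma_\epsilon(2\pi-\delta'))$ when first $\epsilon$ and then $\delta'$ tend to zero, along subsequences fixed once and for all.

These projectors commute with $\mathcal B$, since $g\to1$. They also commute with the Jucys–Murphy elements $J_a=\sum_{b<a}s_{ab}$. Indeed, $\epsilon^{N-a}G_a\to J_a$ for $a<N$, while $\delta'G(\delta')\to J_N$ and $\delta'G(2\pi-\delta')\to-J_N$. Hence each family consists of the projectors onto the lines $\psi\otimes|Q\rangle$, with $\psi$ a Bethe line and $Q$ a tableau of the same shape. In particular, the Bethe lines are mutually orthogonal.

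By (4), $V(\delta')$ is within $CN^9/t$ of a unitary intertwining the eigenprojectors at its two ends. For $\delta'<\delta$ it differs from $V(\delta)$ by the evolutions over two short intervals. On these intervals $G=\pm J_N/\theta'+O(N)$, where $\theta'$ is the distance to $0$ or $2\pi$. So each of the two evolutions is within $CNt\delta$ of a unitary function of $J_N$. Letting $\delta'\to0$, we see that $V(\delta)$ is within (5) of a unitary taking $\Pi^+_j$ to $\Pi_j^-$ for all $j$.

The bound (5) can be made smaller than $1$, and $V(\delta)$ commutes with $J_2,\dots,J_{N-1}$. This permutation of lines therefore preserves the eigenvalues of $J_2,\dots,J_{N-1}$. Restriction to $\mathcal K_\mu\otimes|Q'\rangle$, for one tableau $Q'$ of shape $\mu$, proves the proposition.

### 4.2 Labelling by tableaux

Let $P(\mathsf w)$ be the Schensted insertion tableau of a word $\mathsf w$. The following statement, proved in appendix D, identifies $\tau_\mu$ with the cyclage of Lascoux and Schützenberger [14].

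**Proposition 4.** *There is a bijection $P\mapsto\psi_P$ from the standard tableaux of shape $\lambda$ to the Bethe lines in $S^\lambda$ such that*

$$\tau_\mu\,\psi_{P(\mathsf xa)}=\psi_{P(a\mathsf x)}\tag{6}$$

*whenever the word $\mathsf xa$ is a permutation of $1,\dots,N$ and $P(\mathsf x)$ has shape $\mu$.*

Given $P$ and $\mu$, one finds $P(\mathsf x)$ and $a$ by reverse row insertion from the box $\lambda/\mu$. Then $P(a\mathsf x)$ is obtained by column insertion. This operation can be undone if $\mu$ is known.

For a tableau $P$ with at least two rows, let $\mathrm{cyc}\,P$ be the result of the operation when the removed box ends the last row. Let cyc fix the one-row tableau. In the first case $a\ne N$, since a final letter $N$ would create a box in the first row.

Recall that $\mathrm{maj}\,P(\mathsf w)$ is the sum of those $j$ for which $j+1$ stands to the left of $j$ in $\mathsf w$. Moving $a\ne N$ from the end of the word to its beginning replaces the summand $a$ by $a-1$. Thus cyc lowers maj by one, and $\mathrm{cyc}^mP$ always has one row. For example, for $N=3$, with rows separated by slashes,

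$$1/2/3\ \to\ 12/3\ \to\ 13/2\ \to\ 123.$$

We call the list of shapes of $P,\mathrm{cyc}\,P,\dots,\mathrm{cyc}^{m-1}P$ the *record* of $P$. Running the operations backwards from the one-row tableau recovers $P$ from its record. Both conversions take polynomial time.

### 4.3 The circuit

We describe the circuit for $Z^{-1}$. It acts on a register $\mathcal K$ and consists of $m$ identical rounds:

1. Copy the shape $\lambda$ into a fresh ancilla.
2. If $\lambda\ne(N)$, remove the last box of its last row to get $\mu$, and apply $V_\mu$.

Replace each $V_\mu$ by the unitary of Proposition 3. By (6), the resulting ideal circuit takes a vector of $\psi_P$ to the vector of the trivial representation, times a phase, with the record of $P$ in the ancillas. A reversible classical computation replaces the record by $P$. The ideal circuit therefore implements the inverse of a unitary $Z$ as in Theorem 1.

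With $t=CN^{11}/\varepsilon$ and $\delta=t^{-2}$, the errors (5) of the $m$ rounds add up to at most $\varepsilon/2$.

It remains to implement $V_\mu$. Append the tableau $Q$ of shape $\lambda$ whose first $N-1$ entries fill $\mu$ row by row. The inverse quantum Fourier transform of $S_N$, which has polynomial size [15], takes the two registers to $\mathcal H$. Apply $V(\delta)$, transform back, and erase the second tableau, which is a function of $\mu$ and the new shape.

Each term $r_{Nb}$ of $G$ acts only on the two registers $n_N,n_b$ and has scalar square, so its exponential is an elementary operation. The norms of $tG$ and $t\,\partial_\theta G$ are at most $CNt/\delta^2$. A first-order product formula with polynomially many steps therefore approximates $V(\delta)$ to any inverse polynomial accuracy. This proves Theorem 1.

## 5 Application to the (super)spin chains

Since $Z$ preserves every $S^\lambda$, it is a unitary element of $\mathbb C[S_N]$. With the Fourier transform, Theorem 1 implements it in the regular representation.

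Let $\rho$ be the action of $S_N$ on $(\mathbb C^{K|M})^{\otimes N}$ by graded permutations. As in generalized phase estimation [16], the isometry

$$\xi\ \mapsto\ (N!)^{-1/2}\sum_w|w\rangle\otimes\rho(w)^{-1}\xi$$

has an efficient circuit and intertwines $\rho$ with left multiplication on the first factor. Thus $\rho(Z)$ has a circuit of size poly$(N,\log(K+M),1/\varepsilon)$. In the same way one can measure the Young tableau of a state, or exchange two given tableaux of the same shape.

All periodic $gl(K|M)$ transfer matrices lie in $\rho(\mathcal B)$. To see this, use their representation $(u+i\hat D)^{\otimes N}\chi_\lambda(g)$ through the co-derivative $\hat D$ [11,12], and write the supercharacter as a polynomial in the $\mathrm{str}(g-1)^j$, $j\ge1$. The co-derivatives of a given polynomial at $g=1$ are combinations of graded permutations with coefficients independent of $K$ and $M$. The case $K=N$, $M=0$ shows that these combinations belong to $\mathcal B$.

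Consequently, **conjugation by $\rho(Z)$ makes all transfer matrices diagonal in the Young basis.** One can thus measure the label $P$ of a Bethe state without destroying it, and pass from a Bethe state to any other of the same shape.

For $M=0$ the Schur transform [16] prepares every Young basis state, so we obtain every Bethe state, including the descendants, in time poly$(N,K,1/\varepsilon)$.

For $M=1$, which includes the $t$–$J$ model, take the tensor product, over the columns of $\lambda$, of the highest weight vectors of the graded antisymmetric powers. Each factor is a uniform superposition of arrangements with explicit signs, and is easy to prepare. The product is the highest weight vector of type $\lambda$ whose Young tableau is filled column by column. Changing this tableau to $P$ and applying $\rho(Z)$ gives the Bethe state $\psi_P$.

## 6 Conclusions

We have shown that the periodic $gl(K|M)$ chain is diagonalized by a quantum circuit of polynomial size. Nesting does not increase the cost, because the whole construction takes place in the group algebra of $S_N$. Local expectation values in any of the states prepared in sec. 5 can thus be estimated in quantum polynomial time.

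The exponent in (4) has not been optimized. Our cost is polynomial in $1/\varepsilon$, and it would be interesting to make it polynomial in $\log(1/\varepsilon)$. We do not obtain a classical algorithm for the Bethe roots. The XXZ and Hubbard chains are also outside the present method, since they are not described by a subalgebra of $\mathbb C[S_N]$.

## Appendix A. Simple spectrum and the shift of $k$

### A.1 A cyclic vector

Let $Y_a$ be the limit of $G_a$ when $\mathrm{Im}(\phi_a-\phi_b)\to-\infty$ for all $a>b$:

$$Y_a=i\sum_{b<a}s_{ab}\,1_{n_a>n_b}-i\sum_{b>a}s_{ab}\,1_{n_a<n_b}.$$

These operators commute. They increase the number of inversions of $(n_1,\dots,n_N)$, so they are nilpotent. With $s_a=s_{a,a+1}$ they satisfy $s_aY_as_a=Y_{a+1}-is_a$, and $[s_a,Y_b]=0$ for $b\ne a,a+1$. Hence $\mathcal H$ is the module over the graded affine Hecke algebra induced from the character $Y=0$. This module is irreducible by Kato's theorem [17].

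Let $\mathbf 1$ be the sum of all basis vectors, and let $F_j$ be the span of the $Y^\alpha\mathbf 1$ with $|\alpha|\le j$. The spaces $F_j$ are stable under colour permutations, and by irreducibility they exhaust $\mathcal H$. The operators $G_a-Y_a$ and all derivatives of $G_a$ are combinations of colour permutations. Therefore

$$G^\alpha\mathbf 1\equiv Y^\alpha\mathbf 1\pmod{F_{|\alpha|-1}}.$$

So $\mathbf 1$ is cyclic for the commuting Hermitian operators $G_a$, and their joint spectrum is simple.

### A.2 The shift operator

Choose $N!$ multi-indices $\alpha$ such that the $Y^\alpha\mathbf 1$ form a basis adapted to the filtration $F_j$. For $\Psi\in\mathrm{Sol}_k$ put $f=\langle\mathbf 1,\Psi\rangle$. By (3),

$$k^{-|\alpha|}\partial^\alpha f=(\Theta(k)\Psi)_\alpha,$$

where the matrix $\Theta(k)$ is polynomial in $1/k$ and in the cotangents. By A.1 it is a unipotent triangular matrix times a constant invertible one. In particular $\Psi\mapsto f$ is injective for $k\neq0$.

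We use the Matsuo–Cherednik correspondence [18,19]. It states that $f$ is a joint eigenfunction of the commuting Calogero–Sutherland integrals, whose quadratic member is

$$\sum_a\partial_a^2-\sum_{a<b}\frac{k(k-1)}{2\sin^2\frac{\phi_a-\phi_b}2}.$$

The spectral parameter is zero, since the $Y_a$ are nilpotent. The joint eigenspace $\mathcal F_k$ has dimension $N!$ and depends only on $k(k-1)$. Thus $\mathrm{Sol}_k\cong\mathcal F_k=\mathcal F_{1-k}$ for $k\ne0$.

We now obtain Opdam's shift operator as in [20]. The diagonal operator $\mathsf e=\mathrm{sgn}(n_1,\dots,n_N)$ anticommutes with the $G_a$, so it maps $\mathrm{Sol}_k$ to $\mathrm{Sol}_{-k}$. For $k\ne0,-1$ there is therefore a unique $\Psi'\in\mathrm{Sol}_{k+1}$ with $\langle\mathbf 1,\Psi'\rangle=\langle\mathbf 1,\mathsf e\Psi\rangle$, namely

$$\Psi'=\Theta(k+1)^{-1}\,\mathrm{diag}\big((-k/(k+1))^{|\alpha|}\big)\,\Theta(-k)\,\mathsf e\,\Psi.$$

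Two such steps give a matrix $D_0(k,\phi)$ mapping $\mathrm{Sol}_k$ to $\mathrm{Sol}_{k+2}$. It is rational in $k$ and polynomial in the cotangents. It is regular and invertible for $k\ne0,-1,-2$, including $k=\infty$. Since

$$\partial_aD_0=(k+2)G_aD_0-kD_0G_a,$$

the matrix $D_0(\infty,\phi)$ commutes with all $G_a$.

## Appendix B. Monodromy and Kazhdan–Lusztig solutions

### B.1 The Hecke algebra

Define operators on $\mathrm{Sol}_k$ by

$$(T_a\Psi)(\phi)=s_a\Psi(s_a\phi),\qquad(\omega\Psi)(\phi)=\mathsf c\,\Psi(\phi_2,\dots,\phi_N,\phi_1+2\pi).$$

Here $\mathsf c$ is the colour cycle $a\mapsto a+1$. In the first formula $\Psi$ is continued around the wall so that $\phi_{a+1}-\phi_a$ turns by $-\pi$.

It is standard [18,19] that these operators represent the extended affine Hecke algebra $\mathbf H$, with

$$\omega^N=1,\qquad \omega T_a\omega^{-1}=T_{a+1},\qquad(T_a-v)(T_a+v^{-1})=0,\qquad v=e^{-\pi ik}.$$

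The Bernstein generators $X_a$, each a product of $\omega$ and $N-1$ factors $T_b^{\pm1}$, are the monodromies at imaginary infinity. They are unipotent because the $Y_a$ are nilpotent. We write $\mathbf H_n$ for the subalgebra generated by $T_1,\dots,T_{n-1}$.

One step of A.2 commutes with $T_a$ and $\omega$ up to signs, so $D_0$ commutes with $\mathbf H$.

For $k=it$ the space $\mathrm{Sol}_k$ inherits the scalar product of $\mathcal H$, and $\omega$ is unitary. Near a wall the solutions behave as $(\phi_{a+1}-\phi_a)^{ks_a}$ times a vector. The two eigenspaces of $T_a$ are therefore orthogonal, and $T_a$ is Hermitian.

### B.2 Site operators

Let $k$ be imaginary, and let $\mathrm{ev}_\phi:\mathrm{Sol}_k\to\mathcal H$ be evaluation at $\phi$. For a combination $A$ of site permutations put

$$\hat A=\lim_{\phi_N-\phi_1\to0}\mathrm{ev}_\phi^{-1}A\,\mathrm{ev}_\phi.\tag{7}$$

The limit exists, with error $O(|k|(\phi_N-\phi_1))$ for fixed $N$ and $A$. Indeed, near this vertex $G_a$ differs from $\sum_bs_{ab}/(\phi_a-\phi_b)$ by a bounded Hermitian operator. The transport of the latter connection is a unitary element of the colour group algebra, which commutes with $A$.

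Similarly, at a base point tending to the vertex along a ray, $T_1,\dots,T_{N-1}$ tend to elements of the colour group algebra. So $\hat A$ commutes with $\mathbf H_N$.

Both actions are continuous in $k\in i\mathbb R$, both algebras are semisimple there, and at $k=0$ we have the bimodule $\mathcal H$. Hence

$$\mathrm{Sol}_k=\bigoplus_\lambda S^\lambda\otimes S_v^\lambda,\tag{8}$$

where $S^\lambda_v$ is the deformation of $S^\lambda$ to $\mathbf H_N$.

The same argument applies when only the first $N-1$ twists collide. It shows that the projector onto $\mathcal K_\mu\otimes S^\mu$, pulled back by evaluation at $\gamma_\epsilon(\theta)$, tends as $\epsilon\to0$ to the isotypic projector of type $\mu$ for $\mathbf H_{N-1}$.

### B.3 The symmetric solution

Along a fixed ray $\phi=\epsilon\xi$ the system reads

$$\epsilon\partial_\epsilon\Psi=k\,(\Sigma+\epsilon A(\epsilon))\Psi,\qquad \Sigma=\sum_{a<b}s_{ab},\qquad -m\le\Sigma\le m,$$

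with $A$ analytic. Let $\Psi_0=\epsilon^{mk}F(\epsilon)$ be the Frobenius solution with $F(0)=\mathbf 1/\sqrt{N!}$. It is holomorphic for $\mathrm{Re}\,k>-1/(2m)$, and the Taylor coefficients of $F$ are rational in $k$. We have

$$F(\epsilon)=F(0)+k\int_0^\epsilon(\epsilon/\epsilon')^{k(\Sigma-m)}A(\epsilon')F(\epsilon')\,d\epsilon'.$$

For $\mathrm{Re}\,k\ge0$ the matrix power here is a contraction. By Gronwall's inequality, $\Psi_0$ is of exponential type in this half-plane at each point $\phi$.

For imaginary $k$, $\Psi_0$ is a unit vector spanning the component $\lambda=(N)$ of (8). Hence $T_a\Psi_0=v\Psi_0$, and the centre of $\mathbf H$ acts on $\Psi_0$ by scalars. Since the $X_a$ are unipotent, the $SL_N$ character $\chi_\nu(X)$ acts by its dimension $d_\nu$. Also

$$D_0(k)\Psi_0(k)=\kappa(k)\Psi_0(k+2)$$

for a scalar $\kappa(k)$. By analyticity these identities hold for $\mathrm{Re}\,k>0$ as well, and there $\kappa$ is finite and nonzero. Comparing the expansions in $\epsilon$ shows that $\kappa$ is rational. We put $D=D_0/\kappa$.

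### B.4 The basis and its Gram matrix

The extended affine Weyl group consists of the bijections of $\mathbb Z$ with $w(j+N)=w(j)+N$, modulo the shift by $N$. Here $\omega(j)=j+1$, and the translations are $\varpi^\beta(j)=j+N\beta_j$. For $p\in S_N$ put $w_p=p\,\varpi^\beta$, where $\beta_j-\beta_{j+1}$ equals $1$ if $p(j)<p(j+1)$ and $0$ otherwise.

The $w_p$ are exactly the elements with $0<w(j)-w(j+1)<N$ for $1\le j<N$. Their lengths are at most $N^3$, and $\omega w_p=w_{\mathsf cp}$.

Let $C_w$ be the Kazhdan–Lusztig basis, invariant under the bar involution and normalized by $C_w\in T_w+\sum_y v^{-1}\mathbb Z[v^{-1}]T_y$. Let $w_0$ be the longest element of $S_N$. We use two known facts.

* **Positivity** [21]. The coefficients of the $C_w$ in the basis $T_y$, and their structure constants, are Laurent polynomials with nonnegative coefficients. In particular, the value $|C_w|$ at $v=1$, $T_y=1$ lies between $1$ and $2^{\ell(w)}$.
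* **Factorization** (Lusztig and Xi, see [8]). The elements $C_{w_p\varpi^\nu}$, with $\nu$ dominant, form a basis of $\mathbf HC_{w_0}$, and $C_{w_p\varpi^\nu}=\chi_\nu(X)C_{w_p}$.

The formula $hC_{w_0}\mapsto h\Psi_0$ defines a module map $\mathbf HC_{w_0}\to\mathrm{Sol}_k$. Let $B_p$ be the image of $C_{w_p}$, and let $B(k,\phi)$ be the square matrix with columns $B_p(\phi)$.

**Lemma 5.**

(a) *For fixed $\phi$, $B$ is holomorphic near the half-plane $\mathrm{Re}\,k\ge0$ and of exponential type in it. It satisfies $B(k+2)=D(k)B(k)$.*

(b) *$B(it)^\dagger B(it)=\Gamma(e^{\pi t})$, where $\Gamma(v)=\Gamma(1/v)$ is a rational matrix independent of $\phi$. For complex $|v|\ge2$ we have $\|\Gamma(v)-1\|\le e^{CN^3}/|v|$.*

(c) $\int_{\mathbb R}\|\log\Gamma(e^{\pi t})\|\,dt\le CN^9$.

*Proof of (a).* Each $B_p$ is a combination of continuations of $\Psi_0$ along fixed paths, with coefficients that are Laurent polynomials in $v$. The connection is linear in $k$, $v$ is 2-periodic, and $D_0$ commutes with $\mathbf H$. So (a) follows from B.3.

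*Proof of (b).* Let $*$ be the anti-involution $T_w\mapsto T_{w^{-1}}$, which gives the adjoint for imaginary $k$. Put $[N]!=\prod_{j\le N}(v^j-v^{-j})/(v-v^{-1})$, so that $C_{w_0}\Psi_0=[N]!\,\Psi_0$. Writing $C_{w_p}^*C_{w_{p'}}=\sum_\nu a_\nu\,\chi_\nu(X)C_{w_0}$, we get

$$\Gamma_{pp'}=\frac1{[N]!}\sum_\nu a_\nu d_\nu.\tag{9}$$

The $a_\nu$ are structure constants. They are thus invariant under $v\to1/v$ and have nonnegative integer coefficients. Specialization at $v=1$, $T_y=1$ gives $\sum_\nu a_\nu(1)d_\nu\le4^{N^3}$.

Let $(\,,)$ be the trace form on $\mathbf H$, in which the $T_w$ are orthonormal. For every dominant $\nu'$,

$$(\chi_{\nu'}C_{w_p},C_{w_{p'}})=\sum_\nu\frac{a_\nu}{[N]!}\,(\chi_{\nu'}C_{w_0},\chi_\nu C_{w_0}).$$

By factorization, all arguments of the form are Kazhdan–Lusztig elements, and these are orthonormal up to $O(v^{-1})$. Solving this finite linear system gives $a_\nu/[N]!=\delta_{pp'}\delta_{\nu0}+O(v^{-1})$.

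Thus $[N]!\,(\Gamma_{pp'}-\delta_{pp'})$ is a Laurent polynomial of degree less than $m$, and the sum of the moduli of its coefficients is at most $4^{N^3}+N!$. Since $|[N]!|\ge(3/5)^N|v|^m$ for $|v|\ge2$, (b) follows.

*Proof of (c).* By (b), it suffices to consider $0\le t\le CN^3$. By (9), $\log\|\Gamma\|\le CN^3$ for all real $t$. It remains to bound $\Gamma^{-1}$ for $v\ge1$.

Let $\mathrm{Alt}(f)=\sum_w\mathrm{sgn}(w)\,wf/\prod_{a<b}(X_a-X_b)$, and let $\mathrm{Alt}_1(f)$ be its value at $X=1$. Expand

$$\prod_{a<b}(X_a-X_b')=\sum_\beta X^\beta e_\beta(X').$$

This product vanishes when $X'$ is a nontrivial permutation of $X$. Hence every Laurent polynomial satisfies

$$f=\sum_\beta\mathrm{Alt}(fe_\beta)\,X^\beta.\tag{10}$$

Let $E$ be the orthogonal projector in $\mathbf H_N$ with $ET_a=-v^{-1}E$. Since $f+s_af$ commutes with $T_a$, we have $E(f+s_af)\Psi_0=0$. Antisymmetrizing, we obtain

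$$Ef(X)\Psi_0=\mathrm{Alt}_1(f)\,\Xi,\qquad \Xi=E\,X_1^{N-1}X_2^{N-2}\cdots X_{N-1}\Psi_0.\tag{11}$$

Now take $\Psi=\sum_pz_pB_p$, and write $\sum_pz_pC_{w_p}=f(X)C_{w_0}$. Since $\|T_a^{\pm1}\|=v$, (11) gives

$$|\mathrm{Alt}_1(fe_\beta)|\,\|\Xi\|\le\|e_\beta(X)\|\,\|\Psi\|\le2^mv^{N^3}\|\Psi\|.$$

Each $X^\beta$ in (10) is a product of powers of $\omega$ and at most $N^3$ factors $T_a^{\pm1}=C_{s_a}-v^{\mp1}$. Expand $X^\beta C_{w_0}$ in the Kazhdan–Lusztig basis and replace every $\chi_\nu$ by $d_\nu$. By positivity and the inequality $d_\nu\le|C_{w_p\varpi^\nu}|$, the resulting coefficients of the $C_{w_p}$ are at most $(2v)^{CN^3}$. Therefore (10) implies

$$\|z\|\,\|\Xi\|\le(2v)^{CN^3}\|\Psi\|,\qquad\text{that is,}\qquad\|\Gamma^{-1}\|\le(2v)^{CN^3}\|\Xi\|^{-2}.$$

The element $[N]!\,E$ has coefficients in $\mathbb Z[v^{\pm1}]$. So by (9), $[N]!^2\|\Xi\|^2$ is an integer Laurent polynomial of degree $O(N^3)$ in $v^{\pm1}$. It is not zero. Indeed, for large $v$ the $B_p$ span $\mathrm{Sol}_k$ by (b), and $E\neq0$ there by (8), so $\Xi\neq0$ by (11).

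Its leading coefficient has modulus at least $1$. Denoting its $O(N^3)$ roots by $v_j$, we find

$$\log\|\Gamma^{-1}\|\le CN^3(1+t)+\sum_j\log^+|e^{\pi t}-v_j|^{-1}.$$

The integral over $t\ge0$ of each term in the last sum is bounded by an absolute constant. Integration up to $t=CN^3$ gives (c). ∎

## Appendix C. Proof of the adiabatic estimate

We fix $\phi\in\mathcal A$. None of the constants $C$ below depends on it. Put $I=C_0N^9$, with $C_0$ a sufficiently large absolute constant.

We need two classical results.

* **Cartwright's theorem and the Phragmén–Lindelöf principle** [22]. Let $f$ be holomorphic and of exponential type for $\mathrm{Re}\,k\ge0$, and bounded on the imaginary axis. Suppose that $\limsup\frac1{2n}\log\|f(k_0+2n)\|\le y$ for some $k_0$ with $\mathrm{Re}\,k_0>0$. Then $\|f(k)\|\le e^{y\,\mathrm{Re}\,k}\sup_t\|f(it)\|$. In particular, $f=0$ if $y$ can be taken arbitrarily negative.
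* **Perron's theorem** [23]. Let invertible matrices $A_n$ tend to an invertible matrix $A$. Then the recurrence $\xi_{n+1}=A_n\xi_n$ has a basis of solutions for which the limits of $\|\xi_n\|^{1/n}$ are the moduli of the eigenvalues of $A$, with multiplicities.

### C.1 Removing the exponential growth

By Lemma 5(b), $\det B$ is bounded on the imaginary axis and is not identically zero. If it vanished at a point $k_0$ of the open half-plane, it would vanish at all $k_0+2n$, contrary to the first result above. So $B$ is invertible there.

The rational function $\kappa$ has a finite nonzero limit at infinity. Otherwise $\det B(2n)$ would grow or decay faster than any exponential, and both cases are excluded. Hence $\Phi=D(\infty,\phi)$ exists and is invertible. By A.2 it commutes with the $G_a$, and so with the $\Pi_j(\phi)$.

Let $e^{2y_1}\le\dots\le e^{2y_{N!}}$ be the moduli of the eigenvalues of $\Phi$, and put $y=\mathrm{diag}(y_j)$. Apply Perron's theorem to $B(2n)$, and orthonormalize the resulting constant vectors in the order of increasing growth. We obtain a unitary matrix $O$ such that the $j$-th column of $B(2n)O$ grows at most as $e^{2ny_j+o(n)}$. Therefore

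$$R(k)=B(k)\,O\,e^{-ky}$$

is bounded in the half-plane.

Its determinant has no zeros in the open half-plane and is holomorphic across the imaginary axis. Moreover $\log|\det R(2n)|=o(n)$, because $\det D(k)\to\det\Phi$. So $\det R$ is an outer function, and the entries of $R^{-1}$ belong to the Smirnov class.

On the imaginary axis $\log\|R^{\pm1}\|\le\frac12\|\log\Gamma\|$. The Poisson inequality thus applies to both $R$ and $R^{-1}$:

$$\log\|R(k)^{\pm1}\|\le\frac1{2\pi}\int\frac{\mathrm{Re}\,k}{|k-it|^2}\,\|\log\Gamma(e^{\pi t})\|\,dt\le\frac{CI}{|k|},\qquad|k|\ge I.\tag{12}$$

In the last step we used Lemma 5(c) for $|t|\le|k|/2$ and Lemma 5(b) for the rest.

### C.2 The rate of convergence

Suppose that a holomorphic matrix function $F$ satisfies $\|F^{\pm1}\|\le e^\eta$ in a disc of radius $r$ around $k_0$, with $\eta\le C$. Then

$$\|F'(k_0)\|\le C\eta/r.\tag{13}$$

Indeed, for a unit vector $\xi$ the function $e^{2\eta}-\langle\xi,F(k_0)^{-1}F(k)\xi\rangle$ has nonnegative real part and equals $e^{2\eta}-1$ at the centre. Its derivative there is at most $2(e^{2\eta}-1)/r$, and the norm of a matrix is at most twice its numerical radius.

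By (12) and (13), $\|R'(k)\|\le CI/|k|^2$ in the sector $|\mathrm{Im}\,k|\le4\,\mathrm{Re}\,k$, for $|k|\ge2I$. So $R$ has a unitary limit $R_\infty$ in this sector, and there

$$\|R(k)-R_\infty\|\le CI/|k|.\tag{14}$$

The relation $R(k+2)e^{2y}=D(k)R(k)$ now gives $\Phi=R_\infty e^{2y}R_\infty^{-1}$.

We must extend (14) to the imaginary axis. Let $t\ge4I$ and consider the disc $|k-it|<t/2$. There $O^\dagger\Gamma(v)O$ is holomorphic and within $e^{CN^3-\pi t/2}$ of $1$. Its Gauss decomposition yields a holomorphic upper triangular matrix $\Lambda(k)$ with $\|\Lambda^{\pm1}-1\|\le e^{-t}$, such that $\Lambda^\dagger\Lambda=O^\dagger\Gamma O$ for imaginary $k$. The factors $N!$ lost in this step are absorbed by the choice of $I$. Put

$$\tilde R=B\,O\,\Lambda^{-1}e^{-ky}=R\;e^{ky}\Lambda^{-1}e^{-ky}.$$

The $y_j$ are in increasing order. So for $\mathrm{Re}\,k\ge0$, conjugation by $e^{ky}$ does not increase the entries of an upper triangular matrix. Hence $\|\tilde R-R\|\le e^{-t/2}$ in the right half of the disc.

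On the axis $\tilde R$ is exactly unitary. By Schwarz reflection, $\tilde R(k)=(\tilde R(-\bar k)^\dagger)^{-1}$, so the bound $\log\|\tilde R^{\pm1}\|\le CI/t$ holds in the whole disc. Now (13) gives $\|\tilde R(it)-\tilde R(it+t/4)\|\le CI/t$. Together with (14), this shows that

$$\|B(it,\phi)-\Phi(\phi)^{it/2}\,\Omega(\phi)\|\le CI/t,\tag{15}$$

where $\Omega=R_\infty O^\dagger$ is unitary and independent of $t$.

### C.3 Identification of the limit

Since $U_{it}(\phi',\phi)B(it,\phi)=B(it,\phi')$, (15) gives (4) with

$$W=\Phi(\phi')^{it/2}\,\Omega(\phi')\,\Omega(\phi)^\dagger\,\Phi(\phi)^{-it/2}.$$

It remains to check that $W$ intertwines the eigenprojectors. At every point of $\mathcal A$, a generic combination of the $G_a$ has simple spectrum. We can therefore join $\phi$ to $\phi'$ by a polygonal path whose generator has simple spectrum along each segment. For this fixed path the ordinary adiabatic theorem [24] gives

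$$U_{it}\Pi_j(\phi)U_{it}^{-1}\to\Pi_j(\phi')\qquad(t\to\infty).$$

As $\Phi$ commutes with the projectors, the $t$-independent operator $\Omega(\phi')\Omega(\phi)^\dagger$ intertwines them exactly, and so does $W$. This proves Theorem 2 for $t\ge4I$. For smaller $t$ it is trivial, since two unitaries are at distance at most $2$. ∎

## Appendix D. Proof of the cyclage rule

In this appendix $N$ is fixed, $k=it$, and $t\to\infty$, so that $v\to\infty$. Following [9], we attach to $p\in S_N$ the word $\mathsf w_j=N+1-p^{-1}(j)$, and we write $B_{\mathsf w}=B_p$. Then

$$B_{12\dots N}=\Psi_0,\qquad\omega B_{\mathsf xa}=B_{a\mathsf x}.$$

By Lemma 5(b), the $B_{\mathsf w}$ are orthonormal up to $o(1)$.

**Lemma 6.**

(i) *For $n=N-1$ and $n=N$, the vector $B_{\mathsf w}$ is within $o(1)$ of the isotypic component of $\mathbf H_n$ given by the shape of $P(\mathsf w_1\dots\mathsf w_n)$.*

(ii) *If $P(\mathsf w)=P(\mathsf w')$, there is $h(v)\in\mathbf H_N$ of norm at most $1$ with $hB_{\mathsf w}=B_{\mathsf w'}+o(1)$.*

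*Proof.* We use the Kazhdan–Lusztig description of the left cells of $S_n$ [21,25]. In our conventions, two permutations lie in the same left cell exactly when their words have the same insertion tableau. The cell module is $S^\lambda_v$, where $\lambda$ is the shape of this tableau.

Order the cells so that their initial unions span left ideals of $\mathbf H_n$. With respect to the trace form, the orthogonal complement of one ideal in the next is an irreducible submodule, isomorphic to the cell module. It contains vectors $T_p+o(1)$ for all $p$ in the cell. Any contraction of this submodule is realized by an element of $\mathbf H_n$ of norm at most $1$. So both assertions hold for the vectors $T_p$.

They then hold for $T_pT_z=T_{pz}$, and for $C_{pz}=T_{pz}+o(1)$, whenever $z$ is the shortest element of $S_nz$. For $n=N$ this is the factorization $w_p=p\,\varpi^\beta$. Here $\beta$ depends only on the descents of $p$, which are constant on a left cell. For $n=N-1$ we factor $p$ once more. The word of its $S_{N-1}$ component has the same relative order as $\mathsf w_1\dots\mathsf w_{N-1}$.

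All the vectors involved lie in the span of a fixed finite set of Kazhdan–Lusztig elements of $\mathbf HC_{w_0}$. By Lemma 5(b), the map from this span to $\mathrm{Sol}_k$ stays bounded as $v\to\infty$. This transfers both assertions to the $B_{\mathsf w}$. ∎

Let $\pi_\psi\in\mathbb C[S_N]$ be the site projector onto a Bethe line $\psi$. We say that a word $\mathsf w$ is *attached* to $\psi$ if $\hat\pi_\psi B_{\mathsf w}=B_{\mathsf w}+o(1)$, in the notation (7). A word is attached to at most one line. Since $\hat\pi_\psi$ commutes with $\mathbf H_N$, Lemma 6(ii) shows that attachment depends only on $P(\mathsf w)$.

Let $\mu$ be the shape of $P(\mathsf x)$, and put $\delta=t^{-2}$. Let $\xi_+$ and $\xi_-$ be the values of $B_{\mathsf xa}$ at $\gamma_\epsilon(\delta)$ and $\gamma_\epsilon(2\pi-\delta)$. Choose $\epsilon=\epsilon(t)$ small enough. Then $\xi_-=V(\delta)\xi_++o(1)$, and by Lemma 6(i) and B.2 both vectors lie in $\mathcal K_\mu\otimes S^\mu$ up to $o(1)$.

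The solution $B_{a\mathsf x}=\omega B_{\mathsf xa}$ takes the value $\mathsf c\,\xi_-$ at the point $(-\delta,\epsilon^{N-1},\dots,\epsilon)$. At this point and at $\gamma_\epsilon(\delta)$, the error in (7) is $O(t\delta)=o(1)$. Therefore:

* $\mathsf xa$ is attached to $\psi$ if and only if $\pi_\psi\xi_+=\xi_++o(1)$;
* $a\mathsf x$ is attached to $\psi'$ if and only if $\pi_{\psi'}\xi_-=\xi_-+o(1)$.

In either case the line must lie in $\mathcal K_\mu$. By Proposition 3, $\mathsf xa$ is attached to $\psi$ if and only if $a\mathsf x$ is attached to $\tau_\mu\psi$.

The word $12\dots N$ is attached to the trivial representation. We saw in sec. 4.2, by a purely combinatorial argument, that cyc brings every tableau to the one-row tableau. By induction on maj, every word $\mathsf w$ is attached to a line $\psi_{P(\mathsf w)}$, and these lines satisfy (6).

By Lemma 6(i) and (8), $\psi_P$ lies in $S^\lambda$, where $\lambda$ is the shape of $P$. There are $\dim S^\lambda$ words with insertion tableau $P$, and this number is also the rank of $\hat\pi_{\psi_P}$. As the $B_{\mathsf w}$ are asymptotically orthonormal, different tableaux give different lines. Counting shows that $P\mapsto\psi_P$ is a bijection. This proves Proposition 4. ∎
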